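\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}

\title[Monge-Amp\`ere equations with variable boundary degeneracy]{Schauder estimates for Monge-Amp\`ere equations with variable boundary degeneracy and a sharp condition for smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove boundary $C^{2,\beta}$ estimates for $\det D^2u=f$ when $f$ may vanish on any closed part of $\p\Om$, with an order that changes from point to point. The structural assumption is a scale invariant condition, which for smooth $f$ reads
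$$|\nabla f|\le C\,f/\dist(\cdot,\p\Om).$$
For smooth data the solution is then smooth up to the boundary. The condition is sharp: with any larger power of the distance the solution need not be $C^2$. In the disc, $C^2$ regularity can fail even for a polynomial $f$ that is positive inside.
\end{abstract}
\maketitle

\section{Introduction}

We study the boundary behavior of convex solutions to
\begin{equation}\label{MA}
\det D^2u=f\quad\text{in }\Om,
\end{equation}
where $\Om\subset\R^n$, $n\ge2$, is bounded and convex, and $f$ is positive in $\Om$ but may vanish on $\p\Om$. The question is what should replace the hypothesis $\inf f>0$ in the boundary Schauder theory. Writing $d=\dist(\cdot,\p\Om)$, our answer is the scale invariant condition
\begin{equation}\label{H}
[f]_{C^\alpha(\Om\cap B_{2d(x)}(x))}\le M\,\frac{f(x)}{d(x)^\alpha}.
\end{equation}

When $\inf f>0$, global smoothness is due to Caffarelli-Nirenberg-Spruck \cite{CNS} and Krylov \cite{K}, and the boundary Schauder estimates to Trudinger-Wang \cite{TW} and Savin \cite{S1}. For $f\ge0$, Guan-Trudinger-Wang \cite{GTW} obtained global $C^{1,1}$ bounds when $f^{1/(n-1)}\in C^{1,1}$, and Wang's examples \cite{W} show that this exponent is optimal.

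The boundary theory beyond $C^{1,1}$ has been developed for right hand sides $f=g\,d^a$, with $g>0$ and a fixed power $a$. Smoothness in the plane was proved by Hong-Wang \cite{HW} and Hong-Huang-Wang \cite{HHW}. In all dimensions, Savin \cite{S2} proved a localization theorem and $C^2$ estimates. Building on these, Le and Savin \cite{LS} obtained $C^{2,\beta}$ estimates and the smoothness of the Monge-Amp\`ere eigenfunctions. See \cite{SZ} for negative powers and \cite{QY} for Hessian eigenfunctions. The arguments in \cite{S2,LS} rest on one model solution, $|x'|^2+x_n^{2+a}$, and on its scaling.

No such model exists when $f$ vanishes on only part of $\p\Om$. This already happens for an affine $f$ that vanishes at one boundary point. Condition \eqref{H}, with $\alpha$ small, covers this case. It also holds for $g\,d^a$, for $d^{a(x)}$ with a positive H\"older exponent $a(x)$, and for $\dist(x,\Sigma)^a$ with $\Sigma\subset\p\Om$ an arbitrary closed set. It is preserved by sums and products.

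To state the results, let $0\in\p\Om$ and let $u\in C(\ov\Om)$ be a convex Alexandrov solution of \eqref{MA}, with $f$ bounded. The \emph{tangent plane} $l_z$ at $z\in\p\Om$ is the supporting affine function at $z$ with the largest inner normal slope. We say that $u$ \emph{separates quadratically} near $0$ if, for all $z\in\p\Om$ near $0$, the slopes of the $l_z$ are uniformly bounded and
$$u(x)-l_z(x)\ge c|x-z|^2\quad\text{for all }x\in\p\Om.$$
This is the standard hypothesis in \cite{S1,S2,LS}. It is automatic if $\Om$ is uniformly convex, $\p\Om\in C^2$ and $u=0$ on $\p\Om$.

Our main result is the following Schauder estimate.

\begin{theorem}\label{T1}
Assume that near the origin $\p\Om$ and $u|_{\p\Om}$ are $C^{2,\alpha}$, $u$ separates quadratically, and $f$ is $C^\alpha$ up to the boundary, is positive in $\Om$ and satisfies \eqref{H}. Then $u\in C^{2,\beta}(\ov\Om\cap B_\rho)$ for some $\beta,\rho>0$.
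\end{theorem}

We do not optimize $\beta$; for $f=g\,d^a$ an explicit exponent is given in \cite{LS}. The second theorem gives the higher derivatives.

\begin{theorem}\label{T2}
In Theorem \ref{T1}, assume also that near the origin $\p\Om$ and $u|_{\p\Om}$ are $C^\infty$ and $f(x)=F(x,u(x))$, with $F\in C^\infty(\R^n\times\R)$. Then $u\in C^\infty(\ov\Om\cap B_\rho)$ for some $\rho>0$.
\end{theorem}

An eigenfunction on a smooth uniformly convex domain is Lipschitz and comparable to $-d$, so $(-\lambda u)^n$ satisfies \eqref{H}. Thus Theorem \ref{T2} contains the smoothness theorem of \cite{LS}. Its proof does not use the localization theorem of \cite{S2}.

For the Dirichlet problem with smooth $f$ we can locate the exact power of the distance at which regularity is lost.

\begin{theorem}\label{T3}
Let $\Om$ be smooth and uniformly convex. Let $f\in C^\infty(\ov\Om)$ be positive in $\Om$, with
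\begin{equation}\label{Hg}
|\nabla f|\le C\,d^{-\gamma}f,
\end{equation}
and let $u$ solve \eqref{MA} with $u=0$ on $\p\Om$.

(i) If $\gamma\le1$, then $u\in C^\infty(\ov\Om)$.

(ii) For every $\gamma>1$ and $n\ge2$ there is such an $f$ on the unit ball for which $u\notin C^2(\ov B_1)$.
\end{theorem}

So the theorem of Caffarelli-Nirenberg-Spruck and Krylov is false if $f$ is assumed positive only in the open domain. Analyticity of the data does not restore it.

\begin{theorem}\label{T4}
For small $\eps>0$, the convex solution of
$$\det D^2u=x_1^2+\eps(1-x_2^2)^6\quad\text{in }B_1\subset\R^2,\qquad u=0\quad\text{on }\p B_1,$$
does not belong to $C^2(\ov B_1)$.
\end{theorem}

Section \ref{s2} contains the quantitative form of Theorem \ref{T1} and divides its proof into three propositions. The first is a $C^{1,1}$ estimate at boundary points, valid for every H\"older continuous $f\ge0$. The propositions are proved in Sections \ref{s3}--\ref{s5}. Theorems \ref{T2} and \ref{T3}(i) are proved in Section \ref{s6}, and the counterexamples are constructed in Section \ref{s7}. Two technical lemmas are left to Section \ref{s8}.

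\section{Quantitative form of the estimates}\label{s2}

We write $x=(x',x_n)$ and $m=n-1$, and $B'_r$ denotes a ball in $\R^m$. Fix $\alpha\in(0,\frac1{n+1}]$ and $M\ge2$, and consider the following hypotheses.
\begin{itemize}
\item[(A1)] $\Om\subset B_M$ and $0\le f\le M$. In $B_2$, the $C^{2,\alpha}$ norms of $\p\Om$ and $u|_{\p\Om}$ and the $C^\alpha$ norm of $f$ are at most $M$.
\item[(A2)] For $z\in\p\Om\cap B_1$ we have $|\nabla l_z|\le M$, and $u-l_z\ge|x-z|^2/M$ on $\p\Om$.
\item[(A3)] For $x\in\Om\cap B_1$, condition \eqref{H} holds and $f(x)\ge d(x)^M/M$.
\end{itemize}
Positive constants that depend only on $n,\alpha,M$ are called universal and are denoted by $c,C,\kappa,\delta,\beta,\dots$. We write $a\sim b$ if $ca\le b\le Ca$.

Moving a point along the inner normal so as to double $d$ increases $f$ at most by a universal factor, by \eqref{H}. Iterating, we find that for $x$ near $0$ and $Ld(x)\le c$,
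\begin{equation}\label{chain}
\sup f+d(x)^\alpha[f]_{C^\alpha}\le C(L)f(x)\quad\text{in }\Om\cap B_{Ld(x)}(x).
\end{equation}
The same iteration bounds $f$ below by a power of $d$. Hence, after a dilation, the hypotheses of Theorem \ref{T1} imply (A1)--(A3) with $\alpha$ small and $M$ large.

\begin{theorem}\label{TQ}
If (A1)--(A3) hold, then $\|u\|_{C^{2,\beta}(\ov\Om\cap B_c)}\le C$.
\end{theorem}

All base points $z\in\p\Om$ below are close to the origin. By \emph{coordinates at $z$} we mean that $z$ is moved to $0$, its inner normal is $e_n$, and $u$ is replaced by $u-l_z$. Locally $\p\Om=\{x_n=q(x')\}$, and $u=\ph(x')$ on $\p\Om$. We set
$$Q_z=D^2\ph(0),\qquad s=x_n-q(x'),\qquad U(x',s)=u(x)-\ph(x').$$
Thus $Q_z\sim I$ is a quadratic form on the tangent space $T_z$. Where $u$ is not differentiable, $\nabla u$ stands for any subgradient.

\begin{proposition}[$C^{1,1}$ estimate at the boundary]\label{P1}
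Assume only (A1) and (A2). In coordinates at $z$,
\begin{equation}\label{low}
u\ge c|x'|^2-Cx_n^2\quad\text{in }\Om,
\end{equation}
and in $\Om\cap B_c$ we have $u\le C|x|^2$, $|\nabla u|\le C|x|$ and $|\nabla_{x'}U|\le Cs$.
\end{proposition}

From now on, except in Section \ref{s3}, we also assume (A3). In coordinates at $z$, and for $0<p\le c$, let
$$w=u-px_n,\qquad S_p=\{w<0\},\qquad \ell=\ell(p)=\sup_{S_p}x_n,\qquad f_\ell=f(\ell e_n).$$
On $\p\Om$ we have $x_n\le C|x|^2$, hence $w\ge c|x|^2$. So $S_p$ is an interior section that touches $\p\Om$ only at $z$. The next lemma, proved in Section \ref{s8}, normalizes it.

\begin{lemma}[Rescaling]\label{resc}
(i) We have $cp\le\ell\le Cp^{1/(M+1)}$ and $S_p\subset B_{C\ell}$. The function $w$ has a unique minimum point $x_0=t_0(\tau,1)$. With $Z_0=-w(x_0)$,
$$t_0\sim d(x_0)\sim\ell,\qquad|\tau|\le C,\qquad c\ell^{M+2}\le Z_0\le C\ell^2.$$

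(ii) There is a linear map $Ax=(Ex'+t_0\tau x_n,\,t_0x_n)$, with $|A|\le C\ell$ and $|A^{-1}|\le CZ_0^{-1/2}$, such that $\tilde w=w\circ A/Z_0$ and $\tilde S=A^{-1}S_p$ satisfy
$$B_c(e_n)\subset\tilde S\subset B_C,\qquad|\tilde w|\le C\dist(\cdot,\p\tilde S)^{1/n}\ \text{ in }\tilde S.$$
Moreover $\tilde f:=\det D^2\tilde w$ equals $f\circ A/f_\ell$ times a constant comparable to $1$. In a ball $\cB$ of universal radius centered at $e_n$, we have $\|\tilde w\|_{C^{2,\alpha}}\le C$ and $D^2\tilde w\ge cI$.

(iii) Each $x\in\Om\cap B_c$ is the point $x_0$ for exactly one pair $(z,p)$. The point $z=z(x)$ is the unique minimizer in
\begin{equation}\label{Zdef}
Z(x):=\min_{b\in\p\Om}\big[u(b)-u(x)-\nabla u(x)\cdot(b-x)\big],
\end{equation}
and $Z(x)=Z_0$.
\end{lemma}

The second proposition says that on each of these sections $f$ is almost a function of one variable. That function depends on the section, and we never need to identify it.

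\begin{proposition}[One dimensional profile]\label{P2}
Fix a large universal $R_0$. If $\ell\le c$, there is a smooth function $\mu$ on $[0,R_0]$ with $\|\mu\|_{C^\alpha}\le C$ and
$$|\tilde f(x)-\mu(x_n)|\le C\ell^\kappa\quad\text{in }A^{-1}\Om\cap B_{R_0}.$$
\end{proposition}

It is enough to prove Theorem \ref{TQ} as an a priori estimate, under the assumption
\begin{equation}\label{apriori}
\inf f>0,\qquad u\in C^{2,\alpha}\text{ up to the boundary in some neighborhood of }\p\Om\cap \ov B_{1/2}.
\end{equation}
Indeed, let $u_\eps$ solve $\det D^2u_\eps=f+\eps$ with the boundary values of $u$ (see \cite{Ha}). Then $0\le u-u_\eps\le C\eps^{1/n}$. The tangent planes of $u_\eps$ lie below those of $u$ in $\Om$, and the barrier used for \eqref{low0} below bounds their slopes. So (A1)--(A3) hold uniformly in $\eps$. Savin's theorem \cite{S1} states that (A1), (A2) and $\inf f>0$ give pointwise $C^{2,\alpha}$ estimates at the boundary. Together with the interior estimates, it gives \eqref{apriori} for $u_\eps$.

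\begin{proposition}[Asymptotics of the Hessian]\label{P3}
Assume \eqref{apriori} and let $x_0\in\Om\cap B_c$. In coordinates at $z=z(x_0)$, for all $\xi\in\R^n$,
$$D^2u(x_0)(\xi,\xi)=\big(1+O(\ell^\beta)\big)\Big[Q_z(\xi'-\tau\xi_n,\xi'-\tau\xi_n)+\frac{f(x_0)}{\det Q_z}\,\xi_n^2\Big].$$
\end{proposition}

The main difficulty here, as in \cite{S2}, is the lower bound for the tangential second derivatives, which are only subsolutions of the linearized equation. We obtain it from a maximum principle for the height $Z(x)$ of the maximal interior section. This height is compared with an integral of $f$ over the segment from $z(x)$ to $x$.

We use the comparison principle and Alexandrov's estimate freely (see \cite{G}). We also use Caffarelli's interior estimate \cite{C1}: if a convex function is constant on the boundary of a normalized convex domain, and its Monge-Amp\`ere density is bounded below and bounded in $C^\alpha$, then it is uniformly convex and bounded in $C^{2,\alpha}$ at any fixed distance from the boundary.

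\section{Proof of Proposition \ref{P1}}\label{s3}

We work in coordinates at $z$. Comparison with $c|x'|^2+\Gamma x_n^2-Cx_n$, with $\Gamma$ and then $C$ large, gives
\begin{equation}\label{low0}
u\ge c|x'|^2-Cx_n.
\end{equation}
The first two lemmas follow barrier arguments from \cite{S1,S2}.

\begin{lemma}\label{box}
Suppose that $\{u<h\}\subset\{|x'|\le a,\ x_n\le\ell\}$, where $h\le\min(a^2,\ell)$, and that $f\le f_0$ in $\{u<h\}$. Then $h^n\le Cf_0a^{2m}\ell^2$.
\end{lemma}

\begin{proof}
For small $\eta>0$, the function $\eta x_n+ch(|x'|^2/a^2+x_n^2/\ell^2)$ is below $u$ on $\p\{u<h\}$. Here we use that $x_n\le C|x|^2\le Cu$ on $\p\Om$. If the conclusion fails, this function is a subsolution. Then $u\ge\eta x_n$ near $0$, which contradicts the definition of the tangent plane.
\end{proof}

\begin{lemma}\label{hold}
In $\Om\cap B_c$ we have $u\le C|x|^{1+\alpha}$ and $|\nabla u|\le C|x|^\alpha$.
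\end{lemma}

\begin{proof}
By \eqref{low0} and Lemma \ref{box}, for small $\ell$ there is a point $x$ with $x_n=\ell$, $|x'|\le C\ell^{1/2}$ and $u(x)\le C\ell^{1+1/n}$. For $t\le\ell/2$, write $te_n$ as a convex combination of $x$ and a point $b\in\p\Om$. The weight of $x$ is at most $t/\ell$, and $|b'|\le Ct\ell^{-1/2}$. So $u(te_n)\le C(t\ell^{1/n}+t^2/\ell)$. The choice $\ell=t^{n/(n+1)}$ gives $u(te_n)\le Ct^{1+\alpha}$, and the first bound follows by convexity.

Now apply this bound also at the boundary point $b$ nearest to a given $x$. It gives $|\nabla l_b|\le C|b|^\alpha$ and $|\nabla u(x)-\nabla l_b|\le Cd(x)^\alpha$.
\end{proof}

Applying the lemma at all nearby boundary points we get $|\nabla_{x'}U|\le Cs^\alpha$. Also $|\p_sU|\le C$, and $U(\cdot,s)$ is semiconvex with a universal constant. The next lemma improves the exponent to $1$. We compare $u$ with an affine image of itself, a device used for H\"older right hand sides in \cite{TW}. What matters here is that the losses at successive scales are summable.

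\begin{lemma}[Iteration step]\label{step}
Let $\delta=\alpha/(2n)$, $0<T\le r\le c$, $R=r^{1/4}$ and $|y|\le c$. If $|\nabla_{x'}U(\cdot,T)|\le r$ in $B'_{2R}(y)$, then
$$|\nabla_{x'}U(y,T/2)|\le\frac r2\,(1+Cr^\delta).$$
\end{lemma}

\begin{proof}
The unimodular map $x\mapsto(x'-y,\,x_n-q(y)-\nabla q(y)\cdot(x'-y))$ preserves $s$. Subtracting an affine function from $u$ changes $U$ by a multiple of $s$. So we may assume that $y=0$, that $q$ and $\ph$ vanish to first order at $0$, that $\ph\ge3c_1|x'|^2$, and that $0\le U(0,T)\le CT^{1+\alpha}$.

Let $\xi\in\R^m$ with $|\xi|=r^{1+\delta}$. Define
$$\mathcal Ax=\big(x'+\xi,\ x_n+q(\xi)+\nabla q(\xi)\cdot x'\big),\qquad\hat u(x)=u(\mathcal Ax)-\ph(\xi)-\nabla\ph(\xi)\cdot x'.$$
Then $\det D^2\hat u=f\circ\mathcal A$ and $|\mathcal Ax-x|\le C|\xi|$. Since $q,\ph\in C^{2,\alpha}$,
$$s(\mathcal Ax)=s(x)+O(|\xi|^\alpha|x'|^2),\qquad\hat u(x)=\ph(x')+U\big(x'+\xi,s(\mathcal Ax)\big)+O(|\xi|^\alpha|x'|^2).$$
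Let $D=\{x\in\Om:\ \mathcal Ax\in\Om,\ |x'|<R,\ s<T\}$. Its boundary consists of a top $\{s=T\}$, a side $\{|x'|=R\}$, and a bottom on which $s\le C|\xi|^\alpha|x'|^2$. On the top and the bottom,
\begin{equation}\label{b1}
\hat u-\frac{r|\xi|}T\,s\le u+C|\xi|^\alpha|x'|^2.
\end{equation}
On the side the same inequality holds with an extra error $C|\xi|$.

Next let
$$\psi=c_1|x'|^2+\Gamma s(s-T)+\frac sT\big(U(0,T)-C_1r^2\big).$$
Since $s$ is concave and $r$ is small, on the convex hull of $D$ we have
$$D^2\psi\ge c_1\sum_{i<n}e_i\otimes e_i+2\Gamma\,\nabla s\otimes\nabla s.$$
We fix $\Gamma$ so that $(\det D^2\psi)^{1/n}\ge M^{1/n}+1$. On the top, $u\ge3c_1|x'|^2+U(0,T)-r|x'|$. On the side and the bottom, $s$ is a small multiple of $|x'|^2$. Hence, for $C_1$ large,
\begin{equation}\label{b2}
\psi\le u-c_1|x'|^2\quad\text{on }\p D.
\end{equation}

Set $\sigma=C_2|\xi|^{\alpha/n}$ and
$$\underline u=(1-\sigma)\Big(\hat u-\frac{r|\xi|}T\,s\Big)+\sigma\psi.$$
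This function is convex. By the concavity of $\det^{1/n}$, for $C_2$ large,
$$(\det D^2\underline u)^{1/n}\ge(f\circ\mathcal A)^{1/n}+\sigma\ge f^{1/n}.$$
Since $|\xi|^\alpha\ll\sigma$ and $|\xi|\ll\sigma R^2$, \eqref{b1} and \eqref{b2} give $\underline u\le u$ on $\p D$, and therefore in $D$.

We evaluate at $(0,T/2)$. There $u-\psi\le Cr^2$, because $U(0,T/2)\le U(0,T)/2$ and $T\le r$. Thus
$$U(\xi,T/2)-U(0,T/2)\le\frac r2|\xi|+C\sigma r^2.$$
Choosing $\xi$ in the direction of the gradient and using semiconvexity, we obtain
$$|\nabla_{x'}U(0,T/2)|\le\frac r2+\frac{C\sigma r^2}{|\xi|}+C|\xi|\le\frac r2+Cr^{1+\delta}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Take $T_0\in[c,2c]$ small and $r_0=CT_0^\alpha$. Apply Lemma \ref{step} with $T_j=2^{-j}T_0$ and $r_{j+1}=\frac12r_j(1+Cr_j^\delta)$. The $r_j$ decay geometrically. So the total loss of radius $2\sum r_j^{1/4}$ is small, and $r_j\le C2^{-j}$. This proves $|\nabla_{x'}U|\le Cs$, and hence
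\begin{equation}\label{split}
|u(x)-\ph(x')-u(se_n)|\le Cs|x'|\quad\text{in }\Om\cap B_c.
\end{equation}
This gives \eqref{low} in $B_c$. Outside $B_c$ it follows from \eqref{low0} and $u\ge0$.

By \eqref{low} and Lemma \ref{box}, the set $\{u<h\}$ contains a point with $x_n=c\sqrt h$ and $|x|\le C\sqrt h$. At this point \eqref{split} gives $u(se_n)\le Ch$ with $s\sim\sqrt h$. So $u(se_n)\le Cs^2$ for small $s$, and then $u\le C|x|^2$ by \eqref{split}. The gradient bound follows as in Lemma \ref{hold}.
\end{proof}

\section{Proof of Proposition \ref{P2}}\label{s4}

We show that where $f$ is small, the sections $S_p$ are much longer than they are wide. The argument is modeled on Krylov's boundary oscillation estimate \cite{K}, but is applied to affine functions.

Let $p'=p-Z_0/(2t_0)$. Since $Z_0\le pt_0$, we have $p'>0$. Also $x_0\in S_{p'}$, so
\begin{equation}\label{ell}
\ell(p')\ge c\,\ell(p).
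\end{equation}

\begin{lemma}\label{hopf}
If $L$ is affine and $L\ge0$ in $S_p$, then $L\ge c\,L(x_0)\,x_n/t_0$ in $S_{p'}$.
\end{lemma}

\begin{proof}
We use the variables of Lemma \ref{resc}, in which $S_{p'}=\{\tilde w<-x_n/2\}$, and we assume $L(e_n)=1$.

By convexity $\{\tilde w<1\}\subset B_C$, so $\tilde f\le C$ there by \eqref{chain}. On $A^{-1}\p\Om$ we have $\tilde w\ge c|Ax|^2/Z_0\ge c|x|^2$. Comparison in $\{\tilde w<1\}$ with the barrier used for \eqref{low0} gives $\tilde w\ge c|x'|^2-Cx_n$. Hence
\begin{equation}\label{par}
|x'|^2\le C_0x_n\quad\text{in }\tilde S.
\end{equation}

If $B_r(x)\subset\tilde S$, then $|\nabla L|\le L(x)/r$, so $1=L(e_n)\le CL(x)/r$. Therefore $-\tilde w\le CL^{1/n}$ in $\tilde S$. Let $\eta=1/12$. For any $\theta>0$ there is $\lambda=\lambda(\theta)$ with
$$-\tilde w\le\lambda L+\eta x_n\quad\text{in }\tilde S\cap\{x_n\ge\theta\}.$$
In $\tilde S\cap\{x_n<\theta\}$ we use the barrier
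$$-\lambda L-\eta x_n+\frac\eta{C_0}\big(|x'|^2-C_0x_n\big)+\Gamma x_n(x_n-\theta).$$
Choose $\Gamma$ so that its Hessian determinant exceeds $\tilde f$, and then take $\theta=\eta/\Gamma$. By \eqref{par} and the previous inequality, the barrier is below $\tilde w$ on the boundary of this set. We conclude that $-\tilde w\le\lambda L+x_n/4$ in all of $\tilde S$. Thus $L\ge x_n/(4\lambda)$ in $S_{p'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
It suffices to prove the estimate with $\mu(t)=\tilde f(te_n)$ and then mollify $\mu$. The $C^\alpha$ bound follows from \eqref{chain}. If $f_\ell\ge\ell^{\alpha/2}$, then (A1) shows that $\tilde f$ oscillates by at most $C\ell^{\alpha/2}$, and we are done.

Assume that $f_\ell<\ell^{\alpha/2}$. The points $Ax$ and $A(0,x_n)$ are at distance $|Ex'|$. So, by \eqref{chain}, it is enough to show that
\begin{equation}\label{thin}
|E|\le C\ell^{1+\kappa}\quad\text{for some universal }\kappa>0.
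\end{equation}

Let $p\le P\le c$ and $b=\alpha/(2n)$. The set $\{u<P\ell(P)\}$ lies in $\{x_n\le\ell(P)\}$, and hence in $B_{C\ell(P)}$ by \eqref{low}. There $f\le f_\ell+C\ell(P)^\alpha\le C\ell(P)^{\alpha/2}$. Lemma \ref{box} gives
$$P\le C\ell(P)^{1+b}.$$
Set $P_0=\ell^{1+b/2}$. Taking $P=p$ shows that $p<P_0$. Taking $P=P_0$ then shows that $\ell(P_0)\ge c\ell^{1-b/4}$. Define $P_{j+1}=P_j'$. By \eqref{ell}, for $j\le c|\log\ell|$ we have $\ell(P_j)>\ell$, and so $S_p\subset S_{P_j}$.

Fix a unit vector $e\perp e_n$. We claim that
$$k_j^-x_n-P_0\le x\cdot e\le k_j^+x_n+P_0\ \text{ in }S_{P_j},\qquad0\le k_j^+-k_j^-\le C(1-c)^j.$$
For $j=0$, \eqref{low} gives $|x'|\le C(x_n+\sqrt{P_0x_n})\le Cx_n+P_0$. If the claim holds for $j$, the two inequalities define two nonnegative affine functions on $S_{P_j}$, whose sum is at least $(k_j^+-k_j^-)x_n$. Apply Lemma \ref{hopf} to the one that is larger at the center of $S_{P_j}$. It is at least $c(k_j^+-k_j^-)x_n$ in $S_{P_{j+1}}$, and this proves the claim for $j+1$.

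Taking $j\sim|\log\ell|$, we see that the slice $S_p\cap\{x_n=t_0\}$ has width at most $C\ell^{1+\kappa}$ in each direction $e$. This is \eqref{thin}.
\end{proof}

\section{Proof of Proposition \ref{P3}}\label{s5}

For $x\in\Om\cap B_c$, let $z=z(x)$ and let $t(x)\sim d(x)$ be the distance from $x$ to the tangent hyperplane of $\p\Om$ at $z$. Define
$$\lambda(x)=\max_{0\ne e\in T_z}\frac{u_{ee}(x)}{Q_z(e,e)},\qquad J_b(x)=\frac{t(x)^{2+b}}{\det Q_z}\int_0^1r^{1+b}f\big(z+r(x-z)\big)\,dr,\quad 0\le b\le1.$$
We will show that $\lambda\le1$ and $Z=J_0$, up to small relative errors. The following lemma, proved in Section \ref{s8}, transfers these quantities to an exact solution of a model equation. In the setting of Lemma \ref{resc}, put
$$\tilde Q=E^TQ_zE/Z_0\ge cI,\qquad\omega=1/\det\tilde Q\le C.$$
No upper bound for $\tilde Q$ is known yet.

\begin{lemma}[Model equation]\label{model}
Let $\eps=\ell^\kappa$, with $\kappa\le\alpha$ small and universal. After shrinking $\cB$, there is a smooth function $\bar w$ in $\cB$ with
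$$\det D^2\bar w=\mu(x_n),\qquad\|\bar w\|_{C^{2,\alpha}}\le C,\qquad\|\bar w-\tilde w\|_{C^2}\le C\eps.$$
For $x\in\cB$ we have $t(Ax)=(1+O(\eps))t_0x_n$ and
\begin{align*}
\lambda(Ax)&=(1+O(\eps))\max_{0\ne e\perp e_n}\bar w_{ee}(x)/\tilde Q(e,e),\\
J_b(Ax)/Z_0&=(1+O(\eps))\,t_0^b\,\omega\int_0^{x_n}r^{1+b}\mu(r)\,dr,\\
Z(Ax)/Z_0&=\bar Z(x)+O(\eps),\qquad\bar Z:=x\cdot\nabla\bar w-\bar w-\tfrac12\tilde Q^{-1}(\nabla_{x'}\bar w,\nabla_{x'}\bar w).
\end{align*}
\end{lemma}

We use the partial Legendre transform
$$y=\nabla_{x'}\bar w,\qquad t=x_n,\qquad v(y,t)=x'\cdot y-\bar w.$$
It is defined in a box of universal size around $(y_0,1)$, where $y_0=\nabla_{x'}\bar w(e_n)=O(\eps)$. Let $\mathcal H=D^2_yv=(D^2_{x'}\bar w)^{-1}\sim I$ and $W=\det\mathcal H$. The equation becomes $v_{tt}=-\mu W$, and $\bar Z=v-tv_t-\frac12\tilde Q^{-1}(y,y)$. Therefore
\begin{equation}\label{Zid}
\bar Z_t=t\mu W,\qquad D_y^2\bar Z=\mathcal H-t\mathcal H_t-\tilde Q^{-1}.
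\end{equation}
These two identities give a maximum principle for $\bar Z$ in which $\mu'$ does not appear. For $\mu=t^a$, a bound on $u_n/x_n^{1+a}$ plays a related role in \cite{S2}.

\begin{proof}[Proof of Proposition \ref{P3}]
Let $\delta=\kappa/2$. We first show that
\begin{equation}\label{R}
R_1:=\frac{\lambda-1}{t^\delta}\le C,\qquad R_2:=\frac{|Z-J_0|}{J_\delta}\le C\qquad\text{near the origin.}
\end{equation}

\emph{Step 1: choice of a point.} The $R_i$ are continuous in $\Om\cap B_c$. By Lemma \ref{resc}, $|D^2u|\le C$ and $R_i\le Cd^{-N}$ for a universal $N$.

Next, $\limsup R_i\le0$ as $d\to0$. To see this, use \eqref{apriori} to expand $u$ at $z=z(x)$, with constants that need not be universal. We have $D^2u(z)=Q_z$ on $T_z$, so $\lambda=1+O(d^\alpha)$. Since $\nabla u(x)-\nabla u(z)$ is normal to $T_z$, we have $D^2u(z)(x-z,e)=O(d^{1+\alpha})$ for unit $e\in T_z$. Hence
$$Z=\tfrac12D^2u(z)(x-z,x-z)+O(d^{2+\alpha})=\frac{f(z)\,t^2}{2\det Q_z}+O(d^{2+\alpha})=J_0+O(d^{2+\alpha}).$$

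Let $\zeta=\rho_i-|x|$, where $\rho_1$ is small and universal and $\rho_2=\rho_1/2$. Suppose that the supremum of $\zeta^{2N}R_i$ in $\Om\cap B_{\rho_i}$ is large. Then it is attained at an interior point $x_0$, where $d(x_0)$ is small and $d(x_0)\le\zeta(x_0)^2$. We rescale at $x_0$. On $A\cB$ the weight $\zeta$ varies by a factor $1+O(\ell^{1/2})$, so
\begin{equation}\label{almost}
R_i\le(1+C\eps)R_i(x_0)\quad\text{in }A\cB.
\end{equation}
Put $a=R_i(x_0)t_0^\delta$. To prove \eqref{R} it suffices to show that $a\le C\ell^\delta$.

\emph{Step 2: the bound for $R_1$.} By \eqref{almost} and Lemma \ref{model}, for a suitable $e\perp e_n$ the function $g=\bar w_{ee}/\tilde Q(e,e)$ satisfies
$$g\le(1+C\eps)(1+ax_n^\delta)\ \text{ in }\cB,\qquad g(e_n)\ge(1-C\eps)(1+a).$$
Let $\mathcal L=\bar w^{ij}\p_{ij}$. Differentiating the model equation twice gives $\mathcal Lg\ge0$. Also $\mathcal Lx_n^\delta\le-c$. So $g-ax_n^\delta-c'a|x-e_n|^2$ is a subsolution for a small universal $c'$. The maximum principle in $\cB$ gives $a\le C\eps(1+a)$, and hence $a\le C\eps$.

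Thus $R_1\le C$ in a neighborhood of $\ov B_{\rho_2}$. In the remaining steps, the eigenvalues $\lambda_1,\dots,\lambda_m>0$ of $\mathcal H^{-1}\tilde Q^{-1}$ therefore satisfy
\begin{equation}\label{eig}
\lambda_j\le1+C\ell^\delta,\qquad\prod\lambda_j=\omega/W.
\end{equation}

\emph{Step 3: the bound for $R_2$ when $Z(x_0)>J_0(x_0)$.} Let
$$k(t)=1+at^\delta,\qquad\Phi(t)=\omega\int_0^tr\mu(r)k(r)\,dr.$$
By \eqref{almost} and Lemma \ref{model}, $\Phi(1)=1+O(\eps)$, so $\omega k\sim1$ in the box. Moreover $\bar Z\le\Phi+C\eps$, with equality up to $O(\eps)$ at $(y_0,1)$. For $\sigma=C_1\eps$ with $C_1$ large, the function
$$\bar Z-\Phi-\sigma\Psi,\qquad\Psi:=|y-y_0|^2+\int_1^tr\mu(r)(r-1)\,dr,$$
has an interior maximum. Let $K(t)=\omega k(t)+\sigma(t-1)$. By \eqref{Zid}, the $t$ derivative of this function is $t\mu(W-K)$. So at the maximum
$$W=K,\qquad W_t\le K',\qquad\mathcal H-t\mathcal H_t-\tilde Q^{-1}\le2\sigma I.$$
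Taking the trace of the last inequality against $\mathcal H^{-1}$, we get
$$m-\sum\lambda_j\le\frac{tW_t}W+C\eps\le\frac{tK'}K+C\eps\le\delta\Big(1-\frac1k\Big)+C\eps.$$
On the other hand, $\sum(1-b_j)\ge1-\prod b_j$ for numbers $b_j\in[0,1]$. So \eqref{eig} gives
$$m-\sum\lambda_j\ge1-\frac\omega K-C\ell^\delta\ge1-\frac1k-C\ell^\delta.$$
Since $\delta<1$, we conclude that $1-1/k\le C\ell^\delta$. Hence $a\le C\ell^\delta$.

\emph{Step 4: the bound for $R_2$ when $Z(x_0)<J_0(x_0)$.} Define $\Phi$ as before, but with $k=1-at^\delta$. The identity $Z=J_0-R_2J_\delta$ at $x_0$ forces $\omega\sim1$ and $a\le C$. Now $\bar Z\ge\Phi-C\eps$, with equality up to $O(\eps)$ at $(y_0,1)$. At an interior minimum of $\bar Z-\Phi+\sigma\Psi$ we have $W=\omega(1-at^\delta)+O(\eps)$. But $W\ge\omega(1-C\ell^\delta)$ by \eqref{eig}. Hence $a\le C\ell^\delta$, and \eqref{R} is proved.

\emph{Step 5: conclusion.} Now rescale at an arbitrary $x_0$ near the origin. By \eqref{R}, $\omega\sim1$ and
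$$\bar Z-\omega\int_0^tr\mu(r)\,dr=O(\ell^\delta).$$
The left side is bounded in $C^{1,\alpha}$ as a function of $(y,t)$. By interpolation its gradient is $O(\ell^\beta)$.

The $t$ derivative gives $W=\omega+O(\ell^\beta)$, and then \eqref{eig} gives $\lambda_j=1+O(\ell^\beta)$ for every $j$. The $y$ derivative at $(y_0,1)$, where $\nabla_yv=0$, gives $\nabla_yv_t=O(\ell^\beta)$. Since $\nabla_{x'}\bar w_n=-\mathcal H^{-1}\nabla_yv_t$, we obtain
$$D^2\tilde w(e_n)=\begin{pmatrix}\tilde Q&0\\0&\omega\tilde f(e_n)\end{pmatrix}+O(\ell^\beta).$$
Because $D^2\tilde w(e_n)\sim I$, the error is also a relative one. Undoing the rescaling proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TQ}]
We use coordinates at the origin and take $\beta\le\alpha$. For $i,j<n$ let
$$X_i=e_i+q_i(x')e_n,\qquad Q_{ij}(x')=\ph_{ij}(x')-u_n(x',q(x'))\,q_{ij}(x').$$
The matrix $Q$ is $C^\alpha$. It represents the form $Q_b$ at $b=(x',q(x'))$ in the basis $X_i$. Let $z=z(x)$, so that $|x-z|\le Cs$. Proposition \ref{P3} gives
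$$D^2u(X_i,X_j)=Q_{ij}+O(s^\beta),\qquad D^2u(X_i,x-z)=O(s^{1+\beta}).$$
The first relation says that $U_{ij}=O(s^\beta)$. In the second, write $x-z=se_n+\sum(x_j-z_j)X_j+O(s^2)$ to get
$$sU_{is}+\sum_jQ_{ij}(x_j-z_j)=O(s^{1+\beta}).$$
The minimality of $z$ in \eqref{Zdef} means that $\nabla u(x)\cdot X_i(z')=\ph_i(z')$. Therefore
$$U_i=\nabla u(x)\cdot X_i(x')-\ph_i(x')=-\sum_jQ_{ij}(x_j-z_j)+O(s^{1+\alpha}).$$
So $sU_{is}-U_i=O(s^{1+\beta})$. The bounded function $G=\nabla_{x'}U/s$ thus satisfies $|\nabla G|\le Cs^{\beta-1}$, and it is $C^\beta$ up to the boundary.

We have $D^2u(X_i,e_n)=U_{is}=G_i+O(s^\beta)$. The equation then gives $u_{nn}=G\cdot Q^{-1}G+f/\det Q+O(s^\beta)$. In summary,
$$D^2u=\mathcal M+O(d^\beta),\qquad\|\mathcal M\|_{C^\beta}\le C.$$
By Lemma \ref{resc}, $[D^2u]_{C^\alpha}\le Cd(x)^{-N}$ in the ball of radius $d(x)^N$ around $x$, for a universal $N$. We estimate $|D^2u(x)-D^2u(\hat x)|$ by this bound if $|x-\hat x|\le d(x)^{2N/\alpha}$, and by the last display otherwise. This proves the theorem with a smaller $\beta$.
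\end{proof}

\section{$C^\infty$ regularity up to the boundary}\label{s6}

In this section we prove Theorem \ref{T2}. We use only that $u\in C^{2,\beta}$ and $f\ge cd^M$ near the origin, and constants may now depend on $u$ and on the smooth data. As in \cite{HHW,LS}, a Legendre type transform straightens the degenerate direction. Since there is no fixed model operator, we then gain tangential regularity one frequency at a time, by a form of Bony's paralinearization \cite{B}.

\subsection{An equation in a half-space}
In coordinates at the origin, let $Q(y,p)=D^2\ph(y)-pD^2q(y)$, which is positive definite near $(0,0)$. Define $(y,p)$, $t$ and $V$ by
\begin{gather*}
\nabla u(x)=\big(\nabla\ph(y)-p\nabla q(y),\ p\big),\qquad t=x_n-q(y)-\nabla q(y)\cdot(x'-y),\\
V(y,t)=\ph(y)+\nabla\ph(y)\cdot(x'-y)-u(x).
\end{gather*}
Thus $z(x)=(y,q(y))$ and $t\sim d(x)$. On $\p\Om$ we have $y=x'$, $t=0$ and $\p t/\p x_n=1$. So $x\mapsto(y,t)$ is a $C^{1,\beta}$ diffeomorphism onto a neighborhood of $0$ in $\{t\ge0\}$. Differentiating the definitions gives
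$$V_t=-p,\qquad\nabla_yV=Q(y,p)(x'-y).$$
Hence $V\in C^{2,\beta}$, $V=0$ on $\{t=0\}$, and $(x,u)$ is a smooth function of $(y,t,V,\nabla V)$.

The Jacobian of $\nabla u$ with respect to $(y,t)$ is $-V_{tt}\det Q$. So the equation becomes
\begin{equation}\label{Veq}
V_{tt}+\mathcal F(y,t,V,\nabla V)\,\mathcal G(y,t,\nabla V,D^2V)=0,
\end{equation}
where $\mathcal F=F(x,u)$ and $\mathcal G=(\det Q)^{-1}\det\frac{\p x}{\p(y,t)}$ are smooth. From $x'=y+Q^{-1}\nabla_yV$ we find
\begin{equation}\label{G}
\mathcal G=\frac{\det(Q+D_y^2V)}{(\det Q)^2}+\nabla_yV\cdot\mathcal R(y,t,\nabla V,D^2V),\qquad\mathcal R\text{ smooth}.
\end{equation}

Let $\mu(y,t)=f(x(y,t))$. We claim that, along the solution,
\begin{equation}\label{gl}
|\nabla_y\mu|+|\p\mathcal F/\p(\nabla V)|\le C\sqrt\mu.
\end{equation}
The function $f=F(x,u(x))$ is nonnegative and $C^2$ up to the boundary. In the variables $(x',s)$, Taylor's formula therefore gives $|\nabla_{x'}f|+s|\p_sf|\le C\sqrt f$. The vectors $\p x/\p y_i$ lie within $O(t)$ of $T_{z(x)}$, and this bounds the first term. If we vary $\nabla V$ with $(y,t,V)$ fixed, then $x$ moves by a vector $e\in T_{z(x)}$, and $u$ changes by $\nabla\ph(y)\cdot e'=\nabla u(x)\cdot e$. So the derivative of $\mathcal F$ is $\nabla f\cdot e$, and this bounds the second term.

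Finally, $cd^MI\le D^2u\le CI$ and $D^2u\in C^\beta$. The interior Schauder estimates, rescaled in balls whose radius is a large power of $d$, give
\begin{equation}\label{int}
|D^kV|\le C_kt^{-Nk},
\end{equation}
with $N\ge1$ independent of $k$.

\subsection{Gain of tangential regularity}
Say that $V$ has \emph{tangential regularity $\gamma$} if $V$, $\nabla V$ and $D^2V$ are locally of class $C^\gamma$, $C^{\gamma-1}$ and $C^{\gamma-2}$ in $y$, uniformly for small $t\ge0$. This holds with $\gamma=2+\beta$.

\begin{lemma}\label{gain}
Let $\delta=\beta/(2N)$. Tangential regularity $\gamma\ge2+\beta$ implies tangential regularity $\gamma'$ for all $\gamma'<\gamma+\delta$. Here $\gamma$ and $\gamma'$ are not integers.
\end{lemma}

\begin{proof}
Fix $y_0$, and write $\mu=\mu(y_0,t)$ and $\varrho=|y-y_0|$. Let $(a^{ij})$ be the value of $Q^{-1}/\det Q$ at $(y_0,0)$. It is a positive matrix independent of $t$.

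For fixed $t$, the functions $V$, $\nabla V$, $D^2V$ differ from their Taylor polynomials in $y$ at $y_0$ by $O(\varrho^\gamma)$, $O(\varrho^{\gamma-1})$, $O(\varrho^{\gamma-2})$. We linearize \eqref{Veq} along the segment that joins these polynomials to the true values. On this segment, \eqref{gl} gives
$$\mathcal F=\mu+O(\sqrt\mu\,\varrho+\varrho^2),\qquad\p\mathcal F/\p(\nabla V)=O(\sqrt\mu+\varrho).$$
By \eqref{G}, $\p\mathcal G/\p V_{ij}=a^{ij}+O(t^\beta+\varrho^\beta)$, while the derivatives of $\mathcal G$ in $V_{it}$ and $V_{tt}$ are $O(t+\varrho)$. Consequently, near $y_0$,
\begin{equation}\label{lin}
V_{tt}+\mu\,a^{ij}V_{ij}=g(y,t)+O\Big(\varrho^{\gamma-2}\big[\mu(t^\beta+\varrho^\beta)+\sqrt\mu\,\varrho+\varrho^2\big]\Big).
\end{equation}
Here $g$ collects the terms that involve only the Taylor polynomials. All its $y$ derivatives are bounded, uniformly in $t$.

Let $\eta\in C_c^\infty(\R^m\setminus\{0\})$. For small $r>0$ and $\sigma\ge0$, let $K_{r,\sigma}$ be the kernel with Fourier transform $\eta(r\xi)\exp(-\sigma a^{ij}\xi_i\xi_j)$. All its moments vanish, and
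$$|K_{r,\sigma}(y)|\le C_ke^{-c\sigma/r^2}r^{-m}(1+|y|/r)^{-k}\quad\text{for all }k.$$
Let $\chi(y)$ be a cutoff equal to $1$ near $y_0$, and put
$$\Theta(t,\sigma)=K_{r,\sigma}*(\chi V)(y_0,t),\qquad T=r^{1/(2N)}.$$
We convolve \eqref{lin} with $K_{r,\sigma}$ and use $\sqrt\mu\,r\le\mu r^\delta+r^{2-\delta}$. For $t\le T$ this gives
\begin{equation}\label{heat}
|\Theta_{tt}+\mu\Theta_\sigma|\le Ce^{-c\sigma/r^2}\big(\mu\,r^{\gamma+\delta-2}+r^{\gamma-\delta}\big).
\end{equation}
Also $\Theta(0,\sigma)=0$. For $t\ge T$, \eqref{int} shows that $\Theta$, $\Theta_t$ and $\Theta_{tt}$ are $O(e^{-c\sigma/r^2}r^k)$ for every $k$.

We may treat real and imaginary parts separately. On $[0,T]\times[0,\infty)$ consider
$$b=C_1e^{-c\sigma/r^2}\big(r^{\gamma+\delta}+r^{\gamma-\delta}(T^2-t^2)\big).$$
For $C_1$ large, $(\p_{tt}+\mu\p_\sigma)(\pm\Theta-b)>0$. The function $\pm\Theta-b$ is nonpositive at $t=0$ and $t=T$, and it tends to $0$ as $\sigma\to\infty$. At a positive maximum, including one with $\sigma=0$, both $\p_{tt}$ and $\p_\sigma$ of it would be nonpositive. Hence $|\Theta|\le b$, and in particular $|\Theta(t,0)|\le Cr^{\gamma+\delta}$.

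The same bound with $\eta$ replaced by $a^{ij}\xi_i\xi_j\eta$ gives $|\Theta_\sigma(t,0)|\le Cr^{\gamma+\delta-2}$. Then \eqref{heat} gives $|\Theta_{tt}(t,0)|\le Cr^{\gamma+\delta-2}$. Interpolation on $t$ intervals of length $r$ gives $|\Theta_t(t,0)|\le Cr^{\gamma+\delta-1}$. These bounds are uniform in $t$ and locally uniform in $y_0$. The lemma follows from the Littlewood-Paley characterization of H\"older spaces.
\end{proof}

\subsection{Proofs of Theorems \ref{T2} and \ref{T3}(i)}
By Lemma \ref{gain}, all $y$ derivatives of $V$, $V_t$ and $V_{tt}$ are bounded near the origin. By \eqref{G}, we can solve \eqref{Veq} for $V_{tt}$ as a smooth function of $y,t,V,\nabla V$ and $\nabla_y\nabla V$. Induction on the number of $t$ derivatives bounds all derivatives of $V$. So $V$ is smooth, and then so is $u$. This proves Theorem \ref{T2}.

For Theorem \ref{T3}(i) we check \eqref{H} near $\p\Om$. Integrating \eqref{Hg} gives $f\ge cd^k$ for some integer $k$, and $f\le Cf(x)$ in $B_{d(x)/2}(x)$. Let $P$ be the Taylor polynomial of $f$ at $x$ of degree $k$. In $\Om\cap B_{2d(x)}(x)$ we have
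$$|f-P|+|\nabla(f-P)|\le Cd(x)^k\le Cf(x).$$
So $|P|\le Cf(x)$ in $B_{d(x)/2}(x)$. Since $P$ is a polynomial, $|\nabla P|\le Cf(x)/d(x)$ in $B_{2d(x)}(x)$, and \eqref{H} follows. Theorem \ref{T2} now applies at every boundary point, and interior smoothness follows from \cite{C1}.\qed

\section{Counterexamples}\label{s7}

If $u\in C^2(\ov B_1)$ vanishes on $\p B_1$, its pure tangential second derivatives on $\p B_1$ equal $|\nabla u|$. This is positive when $u$ is convex and nonzero. In both examples, one such derivative tends to $0$ from inside.

\subsection{Proof of Theorem \ref{T3}(ii)}
We prescribe the support function $H(\theta,t)$, $\theta\in S^{n-1}$, of the set $\{u\le-t\}$. Let $\mathcal W=\nabla^2H+HI$, with derivatives taken on the sphere. If $H_t<0$, $H_{tt}<0$ and $\mathcal W>0$, then $H$ defines a smooth function $u$ with positive Hessian. At the point $x=\nabla H+H\theta$,
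\begin{equation}\label{supp}
\nabla u=-\frac\theta{H_t},\qquad D^2u|_{\theta^\perp}=|\nabla u|\,\mathcal W^{-1},\qquad\det D^2u=\frac{-H_{tt}}{(-H_t)^{n+2}\det\mathcal W}.
\end{equation}

Fix $a\in(0,\frac14)$ with $1+5a\le\gamma$, and let
$$r=\exp(-t^{-a}),\qquad\varrho=(\theta_1^2+r^2)^{1/2},\qquad g(\theta_1,t)=\frac\varrho{\log(10/\varrho)}.$$
Choose $R(t)$ on $[0,t_*]$ with $R(0)=1$, $R'(0)=-1$ and $R''<0$. We require that $R''=-rt^{-2}$ for small $t$, and that $R$ be a multiple of $\sqrt{t_*-t}$ near $t_*$. Set
$$H=R(t)+\eps\,\chi(t)\,t\,g(\theta_1,t),$$
where $\chi$ is a cutoff with small support, equal to $1$ near $0$. For $t$ away from $0$, the three sign conditions hold if $\eps$ is small, and $u$ is a quadratic polynomial near its minimum. It remains to study small $t$.

Subscripts $1$ on $g$ denote derivatives in $\theta_1$. Since $1\le\log(10/\varrho)\le Ct^{-a}$, direct differentiation gives
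$$|g_1|\le C,\qquad c\,t^{2a}\le\varrho\,g_{11}\le C,\qquad|g_t|+\varrho|g_{1t}|+t^{1+a}|g_{tt}|\le Crt^{-1-a}.$$
Hence $-H_t\sim1$, $|\nabla H_t|\le Ct^{-a}$ and $-H_{tt}=rt^{-2}(1+O(t^{1-2a}))$. In the direction $\nabla\theta_1$ the matrix $\mathcal W$ has the eigenvalue
$$\Lambda=R+\eps t\big(g-\theta_1g_1+(1-\theta_1^2)g_{11}\big),\qquad c(\varrho+t^{1+2a})\le\varrho\Lambda\le C(\varrho+t).$$
Its other eigenvalues equal $R+\eps t(g-\theta_1g_1)\sim1$. So $u$ is smooth and convex in $B_1$, $u=0$ on $\p B_1$, $t\sim d$, and $f:=\det D^2u>0$. Where $\theta_1=0$, \eqref{supp} gives $u_{11}\le Crt^{-1-2a}\to0$. Thus $u\notin C^2(\ov B_1)$.

To estimate $f$, let $\mathcal D$ denote either $\varrho\,\p_{\theta_1}$ or $t^{1+a}\p_t$. The functions $\theta_1/\varrho$, $r/\varrho$, $t^a$ and $1/\log(10/\varrho)$ have bounded $\mathcal D$ derivatives of all orders. The same is true of $\mathcal D\log\varrho$, $\mathcal D\log r$ and $\mathcal D\log t$. It follows that $|\mathcal D\log\Lambda|\le Ct^{-2a}$, and that the other factors of $f$ in \eqref{supp} have bounded logarithmic $\mathcal D$ derivatives. From $dx=\mathcal W\,d\theta+(\nabla H_t+H_t\theta)\,dt$ we get
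$$|\nabla_xt|\le C,\qquad|\nabla_x\theta_1|\le Ct^{-a}/\Lambda\le C\varrho\,t^{-1-3a}.$$
Therefore $|\nabla\log f|\le Ct^{-1-5a}$, which gives \eqref{Hg}.

For higher derivatives, note that $\varrho\Lambda$ has bounded $\mathcal D$ derivatives of all orders and is at least $ct^{1+2a}$. So each further $x$ derivative costs only a power of $t$, and $|D^kf|\le C_k\,r\,t^{-N_k}\to0$. Hence $f\in C^\infty(\ov B_1)$.\qed

\subsection{Proof of Theorem \ref{T4}}
Write $(x,t)=(x_1,x_2)$. The solution $u$ is even in $x$ and smooth in $B_1$. Suppose that $u\in C^2(\ov B_1)$.

In $\{x>0\}$ we have $u^{ij}(u_x)_{ij}=f_x/f\ge0$, and on $\p B_1$ we have $u_x=|\nabla u|\,x$. The maximum principle gives
\begin{equation}\label{e1}
0\le u_x\le C_1x\quad\text{in }\{x\ge0\},
\end{equation}
with $C_1$ independent of $\eps\le1$.

Let $u^0$ be the solution for $\eps=0$. Its Monge-Amp\`ere measure $\nu=x^2\,dx\,dt$ is doubling on convex sets. By \cite{C2} (see also \cite[Chapter 3]{G}), $u^0$ is strictly convex and $C^1$ in $B_1$. Moreover, its compactly contained sections $S$ of height $h$ are balanced about their centers and satisfy $h^2\sim\nu(S)|S|$. Consider such a section centered at $(0,t)$, with width $a$ in $x$ and length $\ell$ in $t$. Then $h\le Ca^2\ell$ and $(ca,t)\in S$, while $\ell\to0$ as $h\to0$. Hence
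\begin{equation}\label{e2}
u^0_x(x,t)=o(x)\quad\text{as }x\to0,\ \text{ locally uniformly for }|t|<1.
\end{equation}

Let $\Xi(\cdot,t)$ be the inverse function of $u_x(\cdot,t)$. By the partial Legendre transform,
\begin{equation}\label{Xi}
\Xi_{tt}+\Big(\tfrac13\Xi^3+\eps(1-t^2)^6\,\Xi\Big)_{yy}=0.
\end{equation}
We construct a strict subsolution. Let $s(t)$ be smooth on $(-1,1)$, with $0<s\le1-|t|$ and equality for $|t|\ge\frac12$. For $0\le y\le\delta$ define
$$X=C_0\delta^{1/2}\,s\,y\,Y^{-1/4},\qquad Y=y^2+\delta^2s^8,\qquad\Upsilon=C_0\delta^{3/2}s^3\,y\,Y^{-3/4}.$$
A computation gives $(y^3Y^{-3/4})_{yy}\ge\frac34yY^{-3/4}$. We also have $\delta s^4\le Y^{1/2}\le2\delta$, and $s''=0$ near $t=\pm1$. These facts give
$$\big(\tfrac13X^3\big)_{yy}\ge\tfrac14C_0^2\,\Upsilon,\qquad|X_{tt}|\le C\Upsilon,\qquad\eps(1-t^2)^6|X_{yy}|\le C\eps\delta^{-2}\Upsilon,$$
with $C$ independent of $C_0$, $\delta$ and $\eps$. Fix $C_0$ large. Then $X$ is a strict subsolution of \eqref{Xi} for $y>0$, whenever $\eps\le\delta^2$.

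Note that $0\le X\le C_0\delta s$. We claim that, for $\delta$ and then $\eps$ small,
\begin{equation}\label{e3}
u_x(X(y,t),t)\le y\quad\text{on }[0,\delta]\times[-1,1].
\end{equation}
This is clear if $y=0$ or $t=\pm1$. If $y=\delta$ and $s\le(C_0C_1)^{-1}$, it follows from \eqref{e1}. For $y=\delta$ and the remaining $t$, it follows from \eqref{e2}, because $\nabla u\to\nabla u^0$ locally uniformly as $\eps\to0$. If $u_x(X,t)-y$ had a positive maximum $b$, then $X(y,t)$ would touch the solution $\Xi(y+b,t)$ from below at an interior point. This is impossible, so \eqref{e3} holds.

Since $X_y(0,t)=C_0/s$, \eqref{e3} gives $u_{xx}(0,t)\le s(t)/C_0$. This tends to $0$ as $t\to\pm1$, a contradiction.\qed

\section{Rescaling and the model equation}\label{s8}

\subsection{Proof of Lemma \ref{resc}}
The bound $u\le C|x|^2$ gives $\ell\ge cp$. By \eqref{low}, points of $S_p$ satisfy $|x'|^2\le C(x_n^2+px_n)$, so $S_p\subset B_{C\ell}$.

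Suppose that $S_p$ contains a point at height $t$, with $p\le t\le c$. The convex hull of this point and $\p\Om\cap B_{\sqrt{pt}}$ lies in $\{u\le Cpt\}$. It contains an ellipsoid of volume $ct(pt)^{m/2}$ on which $d\ge ct$, and hence $f\ge ct^M$. Comparison with a quadratic polynomial on this ellipsoid gives $(pt)^n\ge ct^{M+2}(pt)^m$. Thus $\ell\le Cp^{1/(M+1)}$.

By \eqref{chain}, $f\le Cf_\ell$ in $S_p$, and $f\ge c(\eta)f_\ell$ in $S_p\cap\{x_n\ge\eta\ell\}$. The lower bound applies to the $\frac12$-dilation of $S_p$ about its center of mass. Comparison with quadratic polynomials then gives
$$Z_0^n\sim f_\ell|S_p|^2.$$
So after we normalize $S_p$ by John's lemma and divide $w$ by $Z_0$, the right hand side is comparable to $f/f_\ell$, and Alexandrov's estimate applies. It shows that $\{w\le-Z_0/4\}$ stays at normalized distance $c$ from $\p S_p$. In particular $x_n\ge c\ell$ on this set.

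The normalized right hand side is therefore bounded below on this set. It is bounded in $C^\alpha$ by \eqref{chain}, since $S_p\subset B_{C\ell}$. Caffarelli's estimate gives the uniqueness of $x_0$ and the $C^{2,\alpha}$ and convexity bounds near it. After a further bounded linear change, the normalizing map preserves $\{x_n=0\}$ and sends $x_0$ to $e_n$. Its inverse $A$ then has the stated form, and $|A|\le C\ell$.

If $b\in\p\Om$ and $|b|\le c\sqrt{Z_0}$, then $(b+x_0)/2\in S_p$, so $|A^{-1}b|\le C$. The vectors $b'-\tau b_n$ cover a ball of radius $c\sqrt{Z_0}$. Hence $|E^{-1}|\le CZ_0^{-1/2}$. It follows that $Z_0\le C\ell^2$ and $|A^{-1}|\le CZ_0^{-1/2}$. Also $Z_0^n\sim f_\ell\ell^2(\det E)^2\ge c\ell^{M+2}Z_0^m$. This proves (i) and (ii).

For (iii), let $l$ be a supporting plane at $x$, and let $b$ be the boundary point nearest to $x$. Proposition \ref{P1} gives $|\nabla l-\nabla l_b|\le Cd(x)$. By (A2), $u-l$ attains its minimum $Z\ge0$ over $\p\Om$ at a point $z$ with $|z-b|\le Cd(x)$. In coordinates at $z$ we have $l+Z=px_n$, with $|p|\le Cd(x)$ and $px_n=u(x)+Z\ge0$ at the point $x$.

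If $p=0$, then $u(x)=0$ and $x$ lies in $S_P$ for every $P>0$, which contradicts (i). So $p>0$, and $x$ is the minimum point of $w$. Uniqueness follows from $w\ge c|x|^2$ on $\p\Om$.\qed

\subsection{Proof of Lemma \ref{model}}
Solve $\det D^2\bar w=\mu(x_n)$ in $\{\tilde w<-\frac12\}$, with boundary value $-\frac12$. On this set $\tilde f\sim1$. Proposition \ref{P2} and comparison with multiples of $\bar w+\frac12$ give $|\bar w-\tilde w|\le C\ell^\kappa$. Both functions are bounded in $C^{2,\alpha}(\cB)$, so interpolation gives the $C^2$ estimate with a smaller $\kappa$.

Let $x\in\cB$ and $\hat x=Ax$. Then $|\nabla w(\hat x)|\le CZ_0|A^{-1}|\le C\sqrt{Z_0}$, and
$$Z(\hat x)=\hat x\cdot\nabla w(\hat x)-w(\hat x)+\min_{b\in\p\Om}\big[w(b)-\nabla w(\hat x)\cdot b\big].$$
Since $w(b)\ge c|b|^2$, the minimizer $\hat z=z(\hat x)$ satisfies $|\hat z|\le C\sqrt{Z_0}$. For boundary points $b$ of this size, $b_n=O(Z_0)$ and $w(b)=\frac12Q_z(b',b')+O(\ell^\alpha Z_0)$. So the minimum equals
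$$-\tfrac12Q_z^{-1}\big(\nabla_{x'}w(\hat x),\nabla_{x'}w(\hat x)\big)+O(\ell^\alpha Z_0).$$
Dividing by $Z_0$ gives the formula for $Z$.

The normals at $\hat z$ and $z$ differ by $O(\sqrt{Z_0})$, and the forms $Q_{\hat z}$ and $Q_z$ differ by $O(\ell^\alpha)$. This gives the formula for $t$. A unit vector $e\in T_{\hat z}$ has last component $O(\sqrt{Z_0})$, so
$$A^{-1}e=(E^{-1}e',0)+O(1),\qquad|E^{-1}e'|\ge c/\ell.$$
As $D^2\tilde w\sim I$, it follows that $u_{ee}(\hat x)=(1+O(\ell))\,u_{e'e'}(\hat x)$. This gives the formula for $\lambda$.

Finally, $A^{-1}\hat z$ is bounded and its last coordinate is $O(\ell)$. By Proposition \ref{P2}, the value of $\tilde f$ at $A^{-1}(\hat z+r(\hat x-\hat z))$ is $\mu(rx_n)+O(\eps)$. The formula for $J_b$ follows from this and from the identities
$$\tilde f=(t_0\det E)^2Z_0^{-n}\,f\circ A,\qquad\det\tilde Q=(\det E)^2Z_0^{-m}\det Q_z.\qed$$

\end{document}
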